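\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\Ai{\mathrm{Ai}}
\def\Tr{\mathrm{Tr}}
\def\e{\varepsilon}
\def\pa{\partial}
\def\L{\mathcal L}
\def\H{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\title{Analytic singularities of the wave trace\\ at the lengths of gliding rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colin de Verdi\`ere, Guillemin and Jerison proved that the wave traces of the Friedlander model and of the disk are $C^\infty$ from the right at the limit points of the length spectrum. We describe the trace at such a point modulo analytic functions, for the Friedlander model and for every strictly convex real-analytic plane domain in which no reflected geodesic has that length. The trace is expressed through one exponentially flat function. For a domain, this function is the wave that creeps around the \emph{outside} of the boundary. It follows that the trace is of Gevrey class $3$ from the right and of no smaller class, and we find the exact growth of its derivatives.
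\end{abstract}

\section*{Introduction}

Let $\Omega\subset\R^2$ be a bounded convex domain whose boundary has length $P$ and curvature $\kappa>0$. Its Dirichlet eigenvalues $\lambda_j$ define the wave trace
\[
Z(t)=\sum_j e^{it\sqrt{\lambda_j}},
\]
which is holomorphic for $\Im t>0$ and a distribution on the real line. Denote by $\L$ the set of lengths of closed reflected geodesics, iterates included. By \cite{AM}, the singularities of $Z$ in $t>0$ lie in the closure of $\L$. The lengths accumulate from the left at each multiple $T=\ell P$ of the perimeter, that is, at the length of a gliding ray. Guillemin asked how $Z(t)$ behaves when $t$ decreases to $T$.

Colin de Verdi\`ere, Guillemin and Jerison showed by separation of variables that $Z$ is $C^\infty$ on $[T,T+\e)$ in two cases. One is the disk \cite{CGJ1}. The other \cite{CGJ2} is the Friedlander operator $-\pa_x^2-(1+x)\pa_y^2$ on $[0,\infty)\times\R/2\pi\Z$, for which
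\begin{equation}\label{ZF}
Z(t)=2\sum_{m,n\ge1}\exp\Big(it\sqrt{n^2+\omega_mn^{4/3}}\Big).
\end{equation}
Here $0>-\omega_1>-\omega_2>\cdots$ are the zeros of the Airy function. In this model we put $P=2\pi$ and $\kappa=1/2$.

We go beyond the $C^\infty$ category, and we do not assume that variables separate. Write $\D_\e$ for the disk $|s|<\e$ and $\D^*_\e$ for $\D_\e\setminus(-\e,0]$. A function on an interval is of Gevrey class $\mathcal G^\sigma$ if $|f^{(n)}|\le C^{n+1}n!^\sigma$ for all $n$. Let
\[
A=2^{-1/3}\,\omega_1\,\ell\int_0^P\kappa^{2/3}\,dy .
\]

\begin{theo}\label{main}
Let $T=\ell P$, $\ell\in\N$. Let $Z$ be either the Friedlander trace \eqref{ZF}, or the wave trace of a domain as above with real-analytic boundary and $T\notin\L$. There are $\e>0$, a function $H$ holomorphic in $\D_\e$, and a function $g$ holomorphic in $\D_\e^*$ and real on $(0,\e)$, with the following properties.

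\noindent a) For $s\in\D_\e$ with $\Im s>0$,
\begin{equation}\label{duality}
Z(T+s)=H(s)-2g(s)+\frac i\pi\int_0^\e\frac{g(x)}{s-x}\,dx .
\end{equation}

\noindent b) As $s\to0$, uniformly in closed subsectors of $|\arg s|<\pi$,
\begin{equation}\label{pulse}
g(s)\sim\frac{PA^{3/4}}{2\sqrt\pi\,3^{1/4}}\;s^{-5/4}\exp\Big(-\frac{2A^{3/2}}{3\sqrt{3s}}\Big).
\end{equation}

\noindent c) $Z$ is real-analytic on $(T,T+\e)$ and extends to a $\mathcal G^3$ function on $[T,T+\e/2]$, with
\[
Z^{(n)}(T+)\sim-\frac{3iP}{\pi}\,\frac{(3n+2)!}{A^{3n+3}},\qquad n\to\infty .
\]
Neither $\Re Z$ nor $\Im Z$ is of class $\mathcal G^\sigma$ there for any $\sigma<3$.
\end{theo}

For $s>0$, \eqref{duality} says that $\Re Z(T+s)=\Re H(s)-g(s)$. Thus the Taylor series of $\Re Z$ at $T+$ converges, but its sum differs from $\Re Z$ by the flat term \eqref{pulse}. The Taylor series of $\Im Z$ diverges. For $s<0$ we get $\Re Z(T+s)=\Re H(s)-2\Re g(s+i0)$. For a domain, $g$ is defined by the wave equation \emph{outside} $\Omega$; see \eqref{gdef}. So the infinitely many singularities of $Z$ just below $T$ are those of the analytic continuation of an exterior creeping wave.

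Some hypothesis like $T\notin\L$ is needed, since a reflected geodesic of length $T$ will as a rule produce a singularity of its own \cite{GM}. We do not treat such coincidences. They never occur in the Friedlander model \cite{CGJ2} or in the disk, because $\pi$ is transcendental.

The exponent $3$ is familiar from exterior problems, through the work of Lebeau \cite{Le} and Bardos, Lebeau and Rauch \cite{BLR}. The form of \eqref{pulse} is that of the creeping wave law of Friedlander \cite{F} and Keller \cite{K}, whose high frequency version in the plane was justified in \cite{PZ}. Our contribution is the identity \eqref{duality} and what it implies for the interior spectrum. The lengths to the left of $T$ are studied in \cite{MM}, and recently for analytic boundaries in \cite{Zh}.

The proof uses the multiple reflection expansion of Balian and Bloch \cite{BB}; see also \cite{Ze}. The difficulty is that all numbers of reflections contribute at $T$, so every estimate has to be uniform in that number. Section \ref{sec:poly} contains the geometry and Section \ref{sec:series} the expansion. In Section \ref{sec:loc} we show that only nearly gliding polygons matter, and we derive \eqref{duality} from the parity of their number of sides. In Section \ref{sec:ray} we sum the expansion along one ray of complex frequencies, where it becomes a Volterra series. Section \ref{sec:end} finishes the proof for domains, and Section \ref{sec:fried} treats the Friedlander model. Facts about Airy functions are in the Appendix.

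Throughout, $s=t-T$. We write $u\equiv v$ if $u-v$ extends holomorphically to a neighborhood of $s=0$. Positive constants $c,C$ never depend on the number $q$ of sides.

\section{Inscribed polygons}\label{sec:poly}

Parametrize $\pa\Omega$ by arc length, $y\mapsto z(y)$, and let $\nu$ be the outer normal. A closed polygon with $q$ sides is given by $y_0\in\R/P\Z$ and steps $w_1,\dots,w_q\in[0,P]$ whose sum is a multiple of $P$. Its vertices are $y_j=y_0+w_1+\dots+w_j$. The length $r_j$ of the $j$th side is $w_j(P-w_j)$ times a positive analytic function of $(y_{j-1},w_j)$. We give that side a travel time $t_j=r_j+e_j$, $e_j\ge0$, and put
\[
t=\sum t_j,\qquad Q_j=t_j^2-r_j^2,\qquad d\pi_q=\prod_j Q_j^{-1/2}\,dt_j\,dy_j .
\]
Let $X_q$ be the set of these configurations with $t\le T+2$.

Let $c_j$ and $c_j'$ be the cosines of the angles between the $j$th side and $z'$ at the beginning and the end of that side. Then $|c_j'-c_j|\le Cr_j^2$, and $1-c_j^2$ and $1-c_j'^2$ are comparable to $r_j^2$. The nonnegative functions
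\[
\Psi_\pm=t\mp\sum r_jc_j
\]
measure the distance to the two gliding rays. The derivatives of $\sum r_j$ with respect to $y_0$ and $w_j$, taken as free variables, are
\[
G_0=\sum_i(c_i'-c_i),\qquad G_j=c_j'+\sum_{i>j}(c_i'-c_i).
\]
Define a vector field by
\[
Vy_0=G_0,\qquad Vw_j=r_j\sum_{i=1}^q r_i(G_j-G_i),\qquad Ve_j=e_j .
\]
It preserves $\sum w_j$, it is tangent to the faces $w_j=0$, $w_j=P$, $e_j=0$, and
\begin{equation}\label{Vt}
Vt=\sum e_j+G_0^2+\sum_{1\le j<i\le q}r_ir_j(G_i-G_j)^2 .
\end{equation}

\begin{prop}\label{noncrit}
Suppose $T\notin\L$. For each $\eta>0$ there is $\eta'>0$, independent of $q$, such that $Vt\ge\eta'$ wherever $|s|\le\eta'$ and $\min\Psi_\pm\ge\eta/2$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of configurations with $t\to T$, $Vt\to0$ and $\min\Psi_\pm\ge\eta/2$. We pass to subsequences freely. By \eqref{Vt}, $\sum e_j\to0$ and $G_0\to0$.

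If $\max r_j\to0$, then $G_j=\pm1+o(1)$ uniformly, according as side $j$ points forward or backward. By \eqref{Vt} the total length of one of the two kinds tends to zero. Hence $\min\Psi_\pm\to0$, a contradiction.

A cyclic relabeling changes $G_i-G_j$ by $0$ or $\pm G_0$, so we may now assume $r_1\ge c$. Let side $q+1$ be side $1$, and put $G_{q+1}=G_1-G_0$. For $1\le j<i\le q+1$,
\begin{equation}\label{Gdiff}
G_i-G_j=c_i-c_j'-\sum_{j<l<i}(c_l'-c_l).
\end{equation}
Suppose that side $j\le q$ converges to a chord of positive length, so that $c_j'$ stays away from $\pm1$. By \eqref{Gdiff} there is a constant $d$, $0<d<r_1$, such that $|G_l-G_j|\ge d$ whenever $l>j$ and $r_{j+1}+\dots+r_l<d$. Let $i\le q+1$ be the first index at which this sum reaches $d$. Then \eqref{Vt} gives $\sum_{j<l<i}r_l\to0$. Hence $r_i\ge d/2$, so $G_i-G_j\to0$, and $c_i-c_j'\to0$. Thus side $i$ converges to the reflection of the limit of side $j$.

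Starting from $j=1$ we obtain successive chords of a reflected geodesic. A chord of length $r$ is followed by one of length at least $r-Cr^2$, so infinitely many of them would have infinite total length. Therefore we reach $i=q+1$ after finitely many steps. This produces a closed geodesic of length $T$, again a contradiction.
\end{proof}

Near a gliding ray we use null coordinates, and we allow negative steps $w_j$. Let $\gamma(y,w)$ be the analytic function on $\R^2$ that equals $|z(y+w)-z(y)|/|w|$ for $|w|\le P$. It satisfies $\gamma=1-\kappa^2w^2/24+O(w^3)$, and $\gamma<1$ for $w\ne0$. With $\gamma_j=\gamma(y_{j-1},w_j)$, put
\begin{equation}\label{null}
w_j=b_j-a_j,\quad t_j=\gamma_j(a_j+b_j),\qquad a_j=a\alpha_j,\quad b_j=(T+a)\beta_j,
\end{equation}
where $\alpha$ and $\beta$ belong to the standard simplex. For a small $\delta>0$, let $U_+\subset X_q$ be the set where $0\le a\le\delta$ and $\max\beta_j\le\delta$. Reversing the orientation of $\pa\Omega$ defines $U_-$, and all statements about $U_+$ apply to it as well. Since $Q_j^{-1/2}dt_j\,dw_j=(a_jb_j)^{-1/2}da_j\,db_j$, we have on $U_+$
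\begin{equation}\label{measure}
d\pi_q=[a(T+a)]^{q/2-1}\,da\,d\alpha\,d\beta\,dy_0 .
\end{equation}
Here $d\alpha$ and $d\beta$ include the weights $\prod\alpha_j^{-1/2}$ and $\prod\beta_j^{-1/2}$, and each has mass $\pi^{q/2}/\Gamma(q/2)$.

\begin{prop}\label{chart}
a) For fixed $(y_0,\alpha,\beta)$ as in $U_+$, the functions $s$ and $\Psi_+$ are holomorphic and uniformly bounded in $|a|\le2\delta$, and $s=2a+O(\delta^2)$. For $|a|\le\delta$,
\[
\pa_as=2+O(\delta),\qquad s=-D+(2+O(\delta))\,a,
\]
where $D=D(y_0,\beta)$ is comparable to $\sum\beta_j^3$.

\noindent b) On $U_+$ we have $\Psi_+\le C(a+|s|)$. If $\eta$ is small in terms of $\delta$, every configuration with $\Psi_+\le2\eta$ and $|s|\le\eta$ lies in $U_+$.
\end{prop}

\begin{proof}
We have $s=2a-\sum(1-\gamma_j)(a_j+b_j)$ and $1-\gamma_j=O(w_j^2)=O(\delta^2)$. Also $r_jc_j=(z(y_j)-z(y_{j-1}))\cdot z'(y_{j-1})$ is analytic and $O(|w_j|)$. Cauchy's estimate now gives (a).

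If $\Psi_+$ is small, all sides are short, since $r_j(1-c_j)\ge cr_j^3$. When all sides are short, take the $w_j$ small and define $a_j,b_j$ by the first two equations in \eqref{null}. Then
\[
\Psi_+\asymp\sum e_j+\sum_{w_j<0}|w_j|+\sum|w_j|^3\asymp\sum a_j+\sum b_j^3,
\]
and $|t-\sum w_j|\le C\Psi_+$. Since $\sum w_j\in P\Z$, this and (a) prove (b).
\end{proof}

\section{The multiple reflection expansion}\label{sec:series}

Let $\Lambda_{\rm int}(t,y,y')$ and $\Lambda_{\rm ext}(t,y,y')$ be the kernels of the Dirichlet-to-Neumann maps of the wave equation inside and outside $\Omega$. In each case the normal points out of the region considered. For $t>0$ they equal $-\pa_\nu\pa_{\nu'}$ applied to the kernel of $\sin(t\sqrt\Delta)/\sqrt\Delta$, where $\Delta\ge0$ is the Dirichlet Laplacian. They are distributions in $t$ depending smoothly on $(y,y')$. Put $\rho=z\cdot\nu$. Rellich's identity \cite{R} says that $\int\rho\,(\pa_\nu u_j)^2dy=2\lambda_j$ for normalized eigenfunctions $u_j$. Hence
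\begin{equation}\label{rellich}
\int_0^P\rho(y)\Lambda_{\rm int}(t,y,y)\,dy=2\,\Re Z'(t),\qquad t>0 .
\end{equation}

Let $\tilde\Lambda(t,y,y')$, with $y,y'\in\R$, be the corresponding kernel on the universal cover of the exterior. It vanishes for $t<|y-y'|$ by finite speed of propagation. We define the \emph{creeping wave} to be the distribution $g$, supported in $s\ge0$, such that
\begin{equation}\label{gdef}
g'(s)=-\int_0^P\rho(y)\,\tilde\Lambda(T+s,y+T,y)\,dy .
\end{equation}

\begin{prop}\label{ext}
$\int_0^P\rho(y)\Lambda_{\rm ext}(T+s,y,y)\,dy\equiv-2g'(s)$.
\end{prop}

\begin{proof}
We have $\Lambda_{\rm ext}(t,y,y)=\sum_n\tilde\Lambda(t,y+nP,y)$. The terms $n=\pm\ell$ are equal by symmetry, and those with $|n|>\ell$ vanish near $T$. It remains to see that $\tilde\Lambda$ is analytic in $t$, locally uniformly, where $t>|y-y'|$.

We use Sj\"ostrand's theorem \cite{S1}: for a solution of the wave equation that vanishes on an analytic boundary, the analytic wave front set up to the boundary is a union of maximal analytic rays. Outside a strictly convex obstacle these rays have unit speed. They consist of straight segments, which reflect at transversal hits, and of boundary arcs joined tangentially to the segments. A ray that leaves the boundary never returns.

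Take the forward solution on the cover with boundary value $\delta_0(t)\varphi$, where $\varphi$ is a finite measure on a compact interval $I$. A ray in its wave front set tends to $I$ as $t\to0$. So its Neumann data are analytic near any compact box $J$ of points $(t,y)$ satisfying $t>\max_{y'\in I}|y-y'|$. For each $M$, the measures $\varphi$ whose Neumann data obey $|\pa_t^n\,\cdot\,|\le M^{n+1}n!$ on $J$ for all $n$ form a closed, convex, symmetric set. By Baire's theorem one of these sets contains a ball about $0$. Taking point masses for $\varphi$ gives the uniform bound.
\end{proof}

Write $r=|z(y)-z(y')|$ and $k(y,y')=(z(y)-z(y'))\cdot\nu(y)/r^2$. The function $k$ is analytic, and $k(y,y)=\kappa/2$. Put $k_j=k(y_{j-1},y_j)$. For $q\ge3$, with $\rho=\rho(y_2)$, let
\begin{align*}
B={}&\rho\,k_1k_3\,t_1t_3\;\nu(y_1)\cdot\nu(y_2)\\
&+\big(Q_1\pa_{y_1}k_1-\tfrac12k_1\pa_{y_1}r_1^2\big)\big(Q_3\pa_{y_2}(\rho k_3)-\tfrac12\rho k_3\pa_{y_2}r_3^2\big),\\
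m_q={}&\frac{(-1)^{q-1}}{2\pi^q}\,B\prod_{j\ge4}k_jt_j .
\end{align*}
Let $\mu_q$ be the image of the measure $m_q\,d\pi_q$ under the map $t:X_q\to\R$. The inequality of arithmetic and geometric means gives $|m_q|\le C^q/q!$. The same bound holds at the nearby complex configurations used below, where $\sum|t_j|\le C$. For the Bessel function $K_0$ we have
\[
K_0(pr)=\int_r^\infty e^{-pt}Q^{-1/2}dt,\qquad Q=t^2-r^2 .
\]
So by Schur's test $\pi_q(X_q)\le e^{q(T+2)}\int\prod K_0(qr_j)\,dy_j\le C^q/q!$. Therefore
\begin{equation}\label{mass}
\int_{X_q}|m_q|\,d\pi_q\le C^q/q!^2 .
\end{equation}
It follows that the series below converge on test functions of class $\mathcal G^{3/2}$. Identities involving them are meant in this sense.

\begin{prop}\label{series}
$\displaystyle\Re Z'\equiv\sum_{q\ge3}\pa_t^{q+1}\mu_q$ \ and \ $\displaystyle g'\equiv\sum_{q\ge3}(-1)^q\pa_t^{q+1}\mu_q$.
\end{prop}

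\begin{proof}
Take Laplace transforms in $t$, with dual variable $p$. Let $S$ and $N$ be the operators on $\pa\Omega$ with kernels $S=K_0(pr)/2\pi$ and
\begin{equation}\label{N}
N=2\pa_\nu S=-\frac{pk}\pi\int_r^\infty e^{-pt}\,tQ^{-1/2}dt=-\frac{p^2k}\pi\int_r^\infty e^{-pt}Q^{1/2}dt .
\end{equation}
Green's formula and the jump relations give
\[
\Lambda_{\rm int}=2(1-N)^{-1}\H,\qquad\Lambda_{\rm ext}=2(1+N)^{-1}\H,
\]
where $\H=-\pa_yS\pa_y+p^2\,\nu\cdot S\nu$ is the hypersingular operator in Maue's form (see \cite{Kr}).

For a test function $\varphi\in\mathcal G^{3/2}$ supported near $T$, we have $|\int e^{pt}\varphi\,dt|\le Ce^{C\Re p-c|p|^{2/3}}$ in $\Re p\ge1$. The two maps $\Lambda$ are polynomially bounded there from $H^{1/2}$ to $H^{-1/2}$. So the Laplace inversion can be carried out on the curve $\Re p=M|p|^{1/2}$. For $M$ large, \eqref{N} gives $\|N\|\le C|p|/(\Re p)^2\le1/2$ on this curve. The operator $N\H$ has order $-2$ and polynomially bounded trace norm. Hence we may expand the inverses and take traces term by term.

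The term $\H$ contributes a multiple of $t^{-3}$. In $\Tr(\rho N^{q-1}\H)$ with $q\ge3$, label the sides so that $\H$ is the second. Move its two derivatives onto the neighboring factors. Use the last form in \eqref{N} for differentiated factors and the preceding form for the others. The result is $p^{q+1}\int e^{-pt}m_q\,d\pi_q$, taken over all $t$, which corresponds to $\pa_t^{q+1}\mu_q$ near $T$.

For $q=2$ both derivatives fall on $\rho N$. Since $(\pa_yr^2)(\pa_{y'}r^2)/r^2$ is analytic and $r^2Q^{-3/2}=-\pa_t(tQ^{-1/2})$, we get a finite sum of derivatives of images of $d\pi_2$ times analytic functions. These are analytic near $T$ by the proof of Proposition \ref{local} below, in which $U_\pm$ are then empty. Now apply \eqref{rellich} and Proposition \ref{ext}.
\end{proof}

\section{Localization and parity}\label{sec:loc}

Let $\mu_q^\pm$ be the part of $\mu_q$ that comes from $U_\pm$.

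\begin{prop}\label{local}
There is $\e>0$, independent of $q$, such that $\mu_q-\mu_q^+-\mu_q^-$ extends holomorphically to $\D_\e$ and is bounded there by $C^q/q!^2$.
\end{prop}

\begin{proof}
We use the Bros--Iagolnitzer criterion (see \cite{S2}). Suppose that a real measure $\mu$ of total variation at most $M$ satisfies
\[
\Big|\int e^{i\lambda t-\lambda(t-t_0)^2}d\mu(t)\Big|\le Me^{-c\lambda}\qquad(\lambda>0,\ |t_0-T|\le c).
\]
Then $\mu$ extends holomorphically, with bound $CM$, to a disk about $T$. Both $C$ and the radius depend only on $c$.

Choose a small $\eta$ as in Proposition \ref{chart}, then $\eta'\ll\eta$ as in Proposition \ref{noncrit}, and let $|t_0-T|\le\eta'/2$. The entire function
\[
\chi(x)=\sqrt{\lambda/\pi}\int_{x-\eta}^{\infty}e^{-\lambda v^2}dv
\]
satisfies
\[
|\chi|\le e^{\lambda(\Im x)^2-\lambda(\Re x-\eta)_+^2},\qquad|1-\chi|\le e^{\lambda(\Im x)^2-\lambda(\eta-\Re x)_+^2}.
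\]
With $\chi_\pm=\chi(\Psi_\pm)$, write
\[
1-1_{U_+}-1_{U_-}=(1-\chi_+-\chi_-)+\sum_\pm\chi_\pm1_{X_q\setminus U_\pm}-\sum_\pm(1-\chi_\pm)1_{U_\pm}.
\]
We integrate each term against $e^{i\lambda t-\lambda(t-t_0)^2}m_q\,d\pi_q$, and show that the result is $O(C^qq!^{-2}e^{-c\lambda})$. For the middle terms this follows from \eqref{mass} and Proposition \ref{chart}(b).

For the first term, multiply $V$ by a smooth function of $t$ equal to $1$ for $t\le T+1$ and to $0$ near $T+2$. Substitute $x+\zeta V(x)$ for $x=(y_0,w,e)$. For small real $\zeta$ this is a change of variables in $X_q$. Now let $\zeta$ be complex with $|\zeta|\le c$. Since $|Vw_j|\le Cr_j$, the vertices move by $O(|\zeta|)$, and each of $r_j,t_j,Q_j$ is multiplied by $1+O(|\zeta|)$. In particular $t$ and $\Psi_\pm$ are holomorphic in $\zeta$ and uniformly bounded.

The first and second derivatives of $r_j$ in $(y_0,w)$ are $O(r_j)$, except that those involving $w_j$ are $O(1)$. So the $G_j$ have bounded derivatives, and the Jacobian matrix of $V$ has bounded absolute column sums. The Jacobian of the substitution is therefore at most $C^q$. The integral is holomorphic in $\zeta$, hence constant. We take $\zeta=i\e_0$ with $\e_0$ small, and the bound \eqref{mass} persists.

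At each real point there are three possibilities. If $|s|\ge\eta'$, the Gaussian is $O(e^{-c\lambda})$. If $|s|\le\eta'$ and one of $\Psi_\pm$ is less than $\eta/2$, then the other exceeds $2\eta$, and $1-\chi_+-\chi_-=O(e^{-c\lambda})$. In these two cases the substitution costs at most a factor $e^{C\e_0\lambda}$. In the remaining case $Vt\ge\eta'$, and after the substitution the factors depending on $\lambda$ are $O(e^{-\lambda(\e_0\eta'-C\e_0^2)})$. This settles the first term.

For the last terms argue in the same way on $U_\pm$, using \eqref{measure} and the field $a(\delta-a)\pa_a$ in place of $V$. Where $|s|\le\eta'$ and $\Psi_\pm\ge\eta/2$, Proposition \ref{chart} gives $c\eta\le a\le\delta/2$. So the derivative of $t$ along this field is bounded below there, as required.
\end{proof}

For $\Im s>0$ let
\[
\mathcal Cu(s)=\frac i\pi\int\frac{\varphi(x)u(x)}{s-x}\,dx,
\]
where $\varphi\in\mathcal G^{3/2}$ has small support and equals $1$ near $0$. Modulo $\equiv$, this depends neither on $\varphi$ nor on analytic changes of $u$. By Cauchy's formula, $\mathcal C$ doubles boundary values from the upper half plane and annihilates those from the lower half plane. In particular $\mathcal C(\Re Z)\equiv Z$.

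\begin{prop}\label{parity}
For small $\e$, the restriction of $g$ to $(0,\e)$ extends to a holomorphic function $g(s)$ on $\D^*_\e$. For $\Im s>0$,
\[
Z(T+s)\equiv\mathcal Cg(s)-2g(s).
\]
\end{prop}

\begin{proof}
By Proposition \ref{chart}(a) we can solve for $a$ as a function of $s\in\D_\delta$. The solution is $s+D$ times a holomorphic function close to $1/2$. So \eqref{measure} gives
\begin{equation}\label{conormal}
\mu_q^+(s)=\int(s+D)_+^{q/2-1}M_q(s,y_0,\alpha,\beta)\,d\alpha\,d\beta\,dy_0,
\end{equation}
where $M_q$ is holomorphic in $\D_\delta$ and bounded by $C^q/q!$. Recall that $D>0$. Together with Proposition \ref{local}, this shows that $\mu_q$ agrees on $(0,\e)$ with a function $f_q$ holomorphic in $\D_\e^*$ and bounded by $C^q/q!^2$. If $q$ is even, $f_q$ is holomorphic in all of $\D_\e$. If $q$ is odd, the square root changes sign across its cut, so
\[
\mu_q(s)=\tfrac12\big(f_q(s+i0)+f_q(s-i0)\big),\qquad-\e<s<\e .
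\]

By Cauchy's estimates, $f=\sum_{q\ \rm odd}f_q^{(q+1)}$ converges in $\D^*_\e$, and the corresponding sum over even $q$ converges in $\D_\e$. Proposition \ref{series} shows that $g'\equiv-f$ on $s>0$. This gives the extension of $g$. The same proposition gives
\[
\Re Z'-g'\equiv2\sum_{q\ \rm odd}\pa^{q+1}\mu_q
\]
on both sides of $s=0$. Apply $\mathcal C$. On the right, we may cut off each $\mu_q$ to $[-\e/2,\e/2]$ before differentiating. Its Cauchy transform then differs from $f_q$ by a function holomorphic and $O(C^q/q!^2)$ in $\D_{\e/4}$. Hence $Z'-\mathcal Cg'\equiv2f\equiv-2g'(s)$, and we integrate once.
\end{proof}

\section{Summation on a complex ray}\label{sec:ray}

Fix $\theta<3\pi/2$ close to $3\pi/2$. Choose $\phi\in(\theta-\pi/2,\pi)$ and put $\tau=e^{-i\phi}$. On the ray $\arg p=\theta$ we have
\begin{equation}\label{signs}
\Re p\le-c|p|,\qquad\Re(p\tau)\ge c|p| .
\end{equation}
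Take $\delta$ small in terms of $\theta$ and $\phi$. Then take $\e$ so small that the statements of Section \ref{sec:loc} hold in $\D_{2\e}$. Define the entire functions
\[
\hat g_0(p)=\int_{-\infty}^\e e^{-ps}g(s)\,ds,\qquad\hat g_\pm(p)=\hat g_0(p)+\int_\e^{\e e^{\mp i\phi}}e^{-ps}g(s)\,ds .
\]
The last integral follows the circle $|s|=\e$ in the slit plane.

\begin{prop}\label{ray}
As $p\to\infty$ with $\arg p=\theta$, we have $\hat g_+(p)\sim P\,e^{-Ap^{1/3}}$.
\end{prop}

\begin{proof}
Put $h=|p|^{-1/3}$. We call a quantity negligible if it is $O(e^{-c|p|^{1/2}})$.

\medskip\noindent\emph{Step 1. Rotation of $a$.}
Up to a negligible boundary term, $p\hat g_+$ is the same transform of $g'$. Insert a $\mathcal G^{3/2}$ cutoff that vanishes for $s\le-\e$ and equals $1$ from $-\e/2$ onward along the path. By Propositions \ref{series} and \ref{local},
\[
g'\equiv\sum_{q,\pm}(-1)^q\pa^{q+1}\mu_q^\pm .
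\]
The holomorphic remainder contributes a negligible amount, because $\Re(ps)\ge c|p|$ on $[-\e,-\e/2]$ and on the chord from $-\e/2$ to $\e\tau$. In the $q$th term integrate by parts $q+1$ times. Since
\[
\sum_q(|p|+q^{3/2})^{q+1}C^q/q!^2\le e^{C'|p|^{1/2}},
\]
all contributions from places where $\Re(ps)\ge c|p|$ are negligible. So, by \eqref{conormal} and Cauchy's theorem, $p\hat g_+=I_++I_-$ up to a negligible error, where
\[
I_\pm=\sum_q(-1)^qp^{q+1}\int e^{-ps}m_q\,d\pi_q .
\]
This integral is taken in the coordinates of $U_\pm$, with $a$ on the segment $[0,\tau\delta/4]$. It suffices to prove that $I_+\sim\frac12Pp\,e^{-Ap^{1/3}}$.

On this segment $\Re(ps)\ge c|pa|$, by \eqref{signs} and Proposition \ref{chart}(a). The part $|a|\ge h^{3/2}$ is therefore at most
\[
e^{-c|p|^{1/2}}\sum_qC^q|p|^{q/2+1}q!^{-3/2}\le e^{-c|p|^{1/2}+C'|p|^{1/3}},
\]
and we discard it. For $|a|\le h^{3/2}$ the integrand is defined by \eqref{null} for every $\beta$ in the simplex, and $s=-D+O(h^{3/2})$. Since $D\ge c$ when $\max\beta_j\ge\delta$, we may drop the restriction on $\beta$.

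\medskip\noindent\emph{Step 2. Forward and backward steps.}
Parametrize the contour by real $a_j^0,b_j^0\ge0$ with $a^0=\sum a_j^0\le h^{3/2}$ and $\sum b_j^0=T+a^0$. Thus $a_j=\tau a_j^0$ and $b_j=b_j^0(T+\tau a^0)/(T+a^0)$. Set
\[
n_j=\min(a_j^0,b_j^0),\quad v_j=a_j^0-n_j,\quad v=\sum v_j,\quad x_j=\frac{T(b_j^0-n_j)}{T+v},
\]
so that $\sum x_j=T$. Keeping the $a_j$ fixed, move each $b_j$ linearly to
\[
b_j=\tau n_j+(1+\tau v/T)\,x_j .
\]
During this homotopy $\sum b_j$ is constant, and the vertices stay within $O(h^{3/2})$ of the real axis. Each $b_j$ stays in the convex sector $-\phi\le\arg b_j\le0$, with modulus comparable to $b_j^0$. By Stokes' theorem the integral is unchanged: the boundary term at $b_j^0=\e_1$ is $O(\e_1^{1/2})$.

Each step is now either \emph{forward}, with $v_j=0$ and $w_j=(1+\tau v/T)x_j$, or \emph{backward}, with $x_j=0$ and $w_j=-\tau v_j$. The measure is the product of the factors $(a_jb_j)^{-1/2}\tau\,dn_j$, a factor $(1+\tau v/T)\,dx_j$ or $\tau\,dv_j$ for each step, and $(1+\tau v/T)^{-1}\delta_0(\sum x_j-T)$.

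As in Step 1, we may discard the part where some $x_j>\delta$. We have $s=\sum(t_j-w_j)$, and on the remaining part \eqref{signs} gives
\begin{equation}\label{decay}
\Re\big(p(t_j-w_j)\big)\ge c|p|\,(n_j+v_j+x_j^3).
\end{equation}
The first three steps together carry the factor $-p^4B/2\pi^3$, and each later step carries $pk_jt_j/\pi$. Integrate the absolute value for a later step over $0<n_j<\infty$. The result is at most
\[
C(1+|p|x_j)^{1/2}e^{-c|p|x_j^3}\ \ \text{(forward)},\qquad Ce^{-c|p|v_j}\ \ \text{(backward)}.
\]
With the weight $e^{-Mx_j/h}$, $M$ large, both have integral less than $1/4$. So the whole series converges absolutely, with sum $O(e^{C/h})$. This remains true if we use only half of the decay \eqref{decay}. We may therefore replace the constraint $\sum n_j+v\le h^{3/2}$ by $v\le h^{3/2}$, with negligible error.

\medskip\noindent\emph{Step 3. Volterra operators.}
Fix $y_0$ and the list of backward lengths. After any number of steps, let $\xi$ be the sum of the $x_j$ so far and $v'$ the sum of the $v_j$ so far. The current vertex is
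\[
y_0+\xi+\tau(v\xi/T-v')=y_0+\xi+O(h^{3/2}).
\]
So between two backward steps, all later forward steps are given by one and the same Volterra operator $\mathsf N$ in the variable $\xi\in[0,T]$. A later backward step is a multiplication operator $\mathsf M=O(e^{-c|p|v_j})$. The first three steps form an operator $\mathsf B$. Sum over the number of forward steps in each run. Then $I_+$ is obtained from the kernel at $(0,T)$ of
\begin{equation}\label{chain}
(1+\tau v/T)^{-1}\,\mathsf B\,(1-\mathsf N)^{-1}\,\mathsf M\,(1-\mathsf N)^{-1}\cdots\mathsf M\,(1-\mathsf N)^{-1}.
\end{equation}
We must sum over the number of factors $\mathsf M$ and the directions of the first three steps, and integrate over $y_0$ and the backward lengths. The operators in \eqref{chain} depend on $v$ and $v'$, but our estimates will not.

Consider operators that are the sum of multiplication by a function $m$ and a kernel $K(\xi,\xi')$ supported in $\xi<\xi'$. Give them the norm
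\[
\sup|m|+\int_0^T\bar K(x)\,dx+\sup_xx\bar K(x),\qquad\bar K(x)=\sup_\xi|K(\xi,\xi+x)| .
\]
This norm is submultiplicative, and it controls $K(0,T)$. Introduce a complex multiple of Lazutkin's parameter \cite{La},
\[
u(\xi)=(e^{-i\pi}p/2)^{1/3}\int_{y_0}^{y_0+\xi}\kappa^{2/3}dy,
\]
and put $\zeta_1=e^{i\pi/3}\omega_1$. Write $u,\kappa$ for values at $\xi$, write $u',\kappa'$ for values at $\xi'$, and let $x=\xi'-\xi$. From now on we multiply every kernel by $(\kappa'/\kappa)^{1/2}e^{\zeta_1(u'-u)}$. This is a conjugation, and it multiplies the kernel at $(0,T)$ by $e^{Ap^{1/3}}$.

Before conjugation, the kernel of $\mathsf N$ for $x<\delta$ is, with $r=\gamma w$,
\[
(1+\tau v/T)\,\frac k\pi\,e^{p(w-r)}\;p\int_0^{\tau\infty}e^{-pE}\frac{r+E}{\sqrt{E(E+2r)}}\,dE .
\]
The last factor, including $p$, equals $(\pi pr/2)^{1/2}+O(|px|^{-1/2})$. Taylor's formula gives, with relative errors $O(h^{3/2}+x^2)$,
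\[
k\approx\tfrac12\kappa^{2/3}\kappa'^{1/3},\qquad r\approx x,\qquad w-r\approx\kappa\kappa'x^3/24,
\]
\[
u'-u\approx(e^{-i\pi}p\,\kappa\kappa'/2)^{1/3}x .
\]
Therefore the conjugated kernel of $\mathsf N$ differs by $O(h^{1/2}(x/h)^{-1/2}e^{-c(x/h)^3})$ from the kernel of the convolution operator
\begin{equation}\label{model}
\mathsf N_0=\mathcal E(u'-u)\,du',\qquad\mathcal E(u)=\frac i{2\sqrt\pi}\,u^{1/2}e^{\zeta_1u-u^3/12}.
\end{equation}
Thus $\|\mathsf N-\mathsf N_0\|\le Ch^{3/2}$. By Proposition \ref{airy} in the Appendix, $(1-\mathsf N_0)^{-1}=1+R(u'-u)\,du'$, where $R$ is bounded and has a limit $R_\infty$. This operator has norm $O(h^{-1})$. Hence
\begin{equation}\label{pert}
\|(1-\mathsf N)^{-1}\|\le Ch^{-1},\qquad\|(1-\mathsf N)^{-1}-(1-\mathsf N_0)^{-1}\|\le Ch^{-1/2}.
\end{equation}

\medskip\noindent\emph{Step 4. The main term.}
Give $w_j$ weight $1$ and $a_j$ weight $3$. By \eqref{decay}, each unit of weight gains a factor $h$. With $r_j=\gamma_jw_j$ we have $t_j=r_j+2\gamma_ja_j$, and $Q_j$ has weight at least $4$. Also
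\[
\tfrac12\pa_{y_1}r_1^2=r_1(1-\kappa^2w_1^2/8+\cdots),\qquad\tfrac12\pa_{y_2}r_3^2=-r_3(1-\kappa^2w_3^2/8+\cdots),
\]
and $\nu(y_1)\cdot\nu(y_2)=1-\kappa^2w_2^2/2+\cdots$. The terms $r_1r_3$ in $B$ cancel. Up to terms of weight at least $5$,
\begin{equation}\label{Bexp}
B=\frac{\rho\kappa^2}4\Big(2a_1w_3+2a_3w_1+\frac{\kappa^2}8w_1w_3(w_1^2+w_3^2-4w_2^2)\Big),
\end{equation}
with $\rho$ and $\kappa$ now evaluated at $y_0$. The measure and exponential of a forward step have norm $O(h^2)$. Those of a backward step give $O(h^3)$ after integration in $v_j$. So $\|\mathsf B\|=O(|p|^4h^4h^6)=O(h^{-2})$ if the first three steps are forward, and each backward step among them gains a factor $h$. By \eqref{pert}, each factor $\mathsf M(1-\mathsf N)^{-1}$ gains $Ch^2$ after integration.

Consequently only the term with no backward step matters. The sum of the conjugated kernels \eqref{chain} at $(0,T)$ is
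\begin{equation}\label{lead}
R_\infty\,\dot u\int\mathsf B(0,\xi)\,d\xi+o(|p|),\qquad\dot u=(e^{-i\pi}p\kappa^2/2)^{1/3},
\end{equation}
uniformly in $y_0$. To leading order, the integral in $a_j$ of $(a_jb_j)^{-1/2}e^{-2pa_j}$ is $(\pi/2pw_j)^{1/2}$. The integrals in $w_j$ then give derivatives at $\zeta_1$ of
\begin{equation}\label{Y}
Y(\zeta)=\int_0^\infty u^{-1/2}e^{\zeta u-u^3/12}\,du .
\end{equation}
By Proposition \ref{airy}, $Y(\zeta_1)=0$. So only the term of \eqref{Bexp} containing $w_2$ contributes, and
\[
\int\mathsf B(0,\xi)\,d\xi=\frac{p^4\rho\kappa^4}{16\pi^3}\Big(\frac\pi{2p}\Big)^{3/2}\dot u^{-11/2}\,Y'(\zeta_1)^2\,Y''(\zeta_1)+o(h^{-2}).
\]
The same proposition gives $Y'(\zeta_1)^2=-4\pi$ and $R_\infty Y''(\zeta_1)=-2i\sqrt\pi$. Moreover $\dot u^{9/2}=i(p/2)^{3/2}\kappa^3$. Hence \eqref{lead} equals $\frac12p\rho\kappa+o(|p|)$. Finally, $\int_0^P\rho\kappa\,dy=-\int_0^Pz\cdot z''\,dy=P$.
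\end{proof}

\section{Proof of the theorem for domains}\label{sec:end}

We first extend Proposition \ref{ray} to a sector. Since $g$ is supported in $s\ge0$, the function $\hat g_0$ is polynomially bounded for $\Re p\ge0$. The difference $\hat g_+-\hat g_0$ is bounded for $\phi-\pi/2\le\arg p\le\pi/2$, and it is $O(e^{-c|p|})$ in interior subsectors. The function $\hat g_+$ has exponential type and is bounded on $\arg p=\theta$. As $\theta-\pi/2<\pi$, the Phragm\'en--Lindel\"of theorem shows that it is polynomially bounded for $\pi/2\le\arg p\le\theta$. The conjugate statements hold for $\hat g_-$.

Fix $\theta_1\in(\phi-\pi/2,\pi/2)$. The rays $\arg p=\pm\theta_1$ divide the sector $|\arg p|\le\theta$ of the logarithmic surface into three parts. Let $\hat g$ equal $\hat g_-$, $\hat g_0$, $\hat g_+$ on them, in order of increasing argument.

As a function of $v=p^{1/3}$, the product $e^{Av}\hat g$ has exponential type in a sector of opening less than $\pi$. It tends to $P$ on both edges. Its two jumps are holomorphic and $O(e^{-c|v|^3})$ in sectors around the two rays, so their Cauchy integrals tend to zero uniformly at infinity. Subtracting these integrals removes the jumps. The theorems of Phragm\'en and Lindel\"of then give
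\begin{equation}\label{sector}
\hat g(p)\sim Pe^{-Ap^{1/3}},\qquad\text{uniformly in }|\arg p|\le\theta .
\end{equation}

Let $|\arg s|\le\pi-\eta$. The phase $sv^3-Av$ has a saddle at $v_0=(A/3s)^{1/2}$, and at $v=v_0+x$ it equals
\[
-\tfrac23Av_0+3sv_0x^2+sx^3 .
\]
Let $\Gamma_s$ consist of the two rays $\arg x=-\frac14\arg s\pm(\frac\pi4+\frac\eta8)$, oriented upward. On them $\Re(sv_0x^2)\le-c|s|^{1/2}|x|^2$ and $\Re(sx^3)\le0$. If $\theta$ is close enough to $3\pi/2$, they lie in $|\arg v|\le\theta/3$.

For small $s>0$, invert the Laplace transform $\hat g_0$ in the sense of distributions, and move the vertical line to $\Gamma_s$. We find that $2\pi i\,g(s)$ equals $\int_{\Gamma_s}e^{ps}\hat g\,dp$ plus correction terms. These are the integrals of $\mp e^{ps}(\hat g_\pm-\hat g_0)$ over the parts of the rays $\arg p=\pm\theta_1$ that lie to the right of $\Gamma_s$. By Cauchy's theorem the whole expression is unchanged by small deformations of the contour. So it is holomorphic in $s$, and it represents $2\pi i\,g$ for all small $s$ with $|\arg s|\le\pi-\eta$. The corrections are $O(\exp(-c|s|^{-3/2}))$. By \eqref{sector} and Laplace's method,
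\begin{equation}\label{saddle}
g(s)\sim\frac P{2\pi i}\int_{\Gamma_s}e^{sv^3-Av}\,3v^2dv\sim\frac{3Pv_0^2}{2\pi}\Big(\frac\pi{3sv_0}\Big)^{1/2}e^{-2Av_0/3}.
\end{equation}
This is part (b).

The distribution $g$ could still differ from this flat function by a distribution supported at $0$. But the Laplace transform of such a term is a polynomial, and \eqref{sector} on $p>0$ forces it to vanish. So Proposition \ref{parity} gives part (a), after $\e$ is decreased.

Part (c) follows from (a) and (b) alone. In \eqref{duality}, push the path of integration into the lower half plane, so that it leaves $0$ along the negative imaginary axis. This shows that $Z$ is analytic for $0<s<\e$. For $0\le s\le\e/2$, the $n$th derivative of the integral is at most
\[
C^{n+1}n!\int_0^\infty e^{-c/\sqrt x}x^{-n-1}dx\le C_1^{n+1}n!^3,\qquad n\ge1 .
\]
Cauchy's estimate gives $|g^{(n)}(s)|\le Cn!\,(2/s)^ne^{-c/\sqrt s}\le C_1^{n+1}n!^3$, and all these derivatives vanish at $0$. Thus $Z\in\mathcal G^3$, and
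\[
Z^{(n)}(T+)=H^{(n)}(0)-\frac{i\,n!}\pi\int_0^\e g(x)x^{-n-1}dx .
\]
The integral concentrates at $x=0$ as $n\to\infty$. By \eqref{saddle} we may replace $g$ in it by the inverse Laplace transform of $Pe^{-Ap^{1/3}}$, and integrate over $(0,\infty)$. Hence
\[
Z^{(n)}(T+)\sim-\frac{iP}\pi\int_0^\infty p^ne^{-Ap^{1/3}}dp=-\frac{3iP}\pi\frac{(3n+2)!}{A^{3n+3}} .
\]
In particular $\Im Z\notin\mathcal G^\sigma$ for $\sigma<3$. If $\Re Z$ were in $\mathcal G^\sigma$ with $1<\sigma<3$, so would be the flat function $g$. Taylor's formula would then give $|g(s)|\le C\exp(-cs^{-1/(\sigma-1)})$, contrary to (b). \qed

\section{The Friedlander model}\label{sec:fried}

Now $T=2\pi\ell$ and $A=T\omega_1/2$. It suffices to prove (a) and (b). We use Poisson summation in the Abel--Plana form. If $b$ is a half-integer and $f$ is holomorphic and rapidly decreasing in $|\arg(\eta-b)|\le\pi/4$, then
\begin{equation}\label{AP}
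\sum_{n>b}f(n)=\sum_{|k|\le K}\int_b^\infty fe^{-2\pi ik\eta}d\eta+\sum_\pm\int_b^{b+e^{\pm i\pi/4}\infty}\frac{f\,e^{\pm2\pi i(K+1)\eta}}{1-e^{\pm2\pi i\eta}}\,d\eta .
\end{equation}

Put $\xi_m=\omega_m^{3/2}$. For large $m$ these are the values of a function $\xi(m)=\frac{3\pi}2(m-\frac14)+O(1/m)$ holomorphic in a right half plane (see the Appendix). Let
\[
\Theta(x)=\sum_m\xi_me^{i\xi_mx},\qquad\Im x>0 .
\]
Apply \eqref{AP} to the tail of this sum, for $x$ near $i$ and $K$ large. Rotating the ray in the $k$th integral, we see that $\Theta$ continues analytically across $\R\setminus\frac43\Z$.

Let $F=\eta^{2/3}(\eta^{2/3}+\xi^{2/3})^{1/2}$ and $f=e^{itF}$. Choose $K$ large and then $u_1>0$ small, and put
\[
W(t,\xi)=\sum_{n\ge1}f(n)-\sum_{|k|\le K}\int_{\xi u_1^3}^\infty fe^{-2\pi ik\eta}d\eta .
\]
With $\Phi_k=tu^2\sqrt{1+u^2}-2\pi ku^3$, the substitution $\eta=\xi_mu^3$ gives
\begin{equation}\label{split}
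Z(t)=2\sum_mW(t,\xi_m)+6\sum_{|k|\le K}\int_{u_1}^\infty\Theta(\Phi_k)\,u^2du,\qquad\Im t>0 .
\end{equation}

\begin{prop}
The first sum in \eqref{split}, the terms with $k\ne\ell$, and the part $u_1\le u\le u_0$ of the term $k=\ell$ all extend holomorphically near $T$. Here $u_0$ is large and $\Phi_\ell(T,u_0)\notin\frac43\Z$.
\end{prop}

\begin{proof}
Let $|\arg\xi|\le\pi/3$. The path from $\xi u_1^3$ follows a circular arc to the real axis and then the axis. For $t$ near $i$, formula \eqref{AP} expresses $W$ as the sum of
\[
\sum_{1\le n<b}f(n)-\sum_{|k|\le K}\int_{\xi u_1^3}^bfe^{-2\pi ik\eta}d\eta
\]
and the two integrals over rays. This continues $W$ to $|t|<T+1$. Take first $b=1/2$. Since $|F|\le|\eta|+|\xi|^{1/3}|\eta|^{2/3}$, our choice of $K$ and $u_1$ gives $|W|\le Ce^{|\xi|/2}$.

Next take $b=|\xi|+O(1)$. Suppose either that $t$ is near $i$, or that $t$ is near the segment $[i,T]$ and $\arg\xi\ge\pi/5$. Then $|f|\le\exp(-c|\xi|^{1/3}|\eta|^{2/3})$ on $[0,b]$ and on the arc. On the arc this dominates $e^{2\pi K|\eta|}$, as $Ku_1$ is small. On the rays $|\pa_\eta F|\le C$, so the integrals over them are $O(|f(b)|)$. Thus $|W|\le Ce^{-c|\xi|^{1/3}}$ in both cases.

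Now apply \eqref{AP}, with $K=0$ there, to the tail of the sum over $m$, for $t$ near $i$. The two integrals over rays converge for $|t|<T+1$ by the first bound. By the second bound the remaining integral can be rotated by $\pi/4$, and it then converges for $t$ near $[i,T]$. This proves the first assertion.

Let $t=T$, and suppose that $\pa_u\Phi_k=0$ at some $u>0$. Then $u$ is algebraic, so $\Phi_k$ is an algebraic multiple of $\pi$. It is not zero, because $\Phi_k/u^3$ has nonvanishing derivative. So no critical value lies in $\frac43\Z$. Also $0<\Phi_k(T,u_1)<\frac43$. Near each point where $\Phi_k\in\frac43\Z$ we can therefore push the path into $\Im\Phi_k>0$. For $k\ne\ell$ we have $\Phi_k\sim2\pi(\ell-k)u^3$ at infinity. We turn the end of the path by $\pm\pi/6$, so that $\Theta(\Phi_k)$ decays exponentially. The resulting integrals are holomorphic near $T$.
\end{proof}

For $|u|\ge u_0$ the function $\Phi_\ell$ is holomorphic and odd in $u$, and
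\[
\Phi_\ell=su^3+\tfrac12(T+s)u+O(1/u).
\]
At $s=0$ its imaginary part is comparable to $\Im u$. So the integral over the arc from $u_0$ to $iu_0$ is holomorphic near $s=0$, and
\[
Z(T+s)\equiv Z_0(s):=6\int_{iu_0}^{e^{i\psi}\infty}\Theta(\Phi_\ell)\,u^2du .
\]
The path follows the circle $|u|=u_0$ and then the ray $\arg u=\psi$, where $0<\psi<\pi$ and $0<\arg s+3\psi<\pi$. On it $\Im\Phi_\ell\ge c|u|$ for small $s$. Varying $\psi$, we see that $Z_0$ is holomorphic and bounded for small $s$ in every closed subsector of $-3\pi<\arg s<\pi$. Define
\[
g(s)=\tfrac12\big(Z_0(se^{-2\pi i})-Z_0(s)\big).
\]
The symmetry $u\mapsto-\bar u$ shows that $g$ is real for $s>0$. Since $Z_0\equiv Z$, the function $g$ is holomorphic in a whole upper half disk, and hence by reflection in some $\D^*_\e$.

The function $Z_0(se^{-2\pi i})$, $0<\arg s<2\pi$, is bounded and has jump $2g$ across the positive axis. The last term of \eqref{duality} has the same jump and is $O(|\log s|)$. So the two differ by a function holomorphic near $0$. This proves (a).

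For (b), put $u=iv/\xi_1^{1/3}$ and join the two paths defining $g$ into the contour $\Gamma_s$ of Section \ref{sec:end}. There $\Im\Phi_\ell\ge c|s|^{-1/2}$, so $\Theta(\Phi_\ell)\sim\xi_1e^{i\xi_1\Phi_\ell}$ uniformly. Moreover
\[
i\xi_1\Phi_\ell=sv^3-Av+O(|sv|+|v|^{-1}).
\]
Laplace's method gives $g(s)\sim-i\int_{\Gamma_s}e^{sv^3-Av}\,3v^2dv$. This is \eqref{saddle} with $P=2\pi$, and the proof of Theorem \ref{main} is complete. \qed

\section*{Appendix: Airy functions}

The classical formulas used here are in \cite[Chapter 9]{DLMF}. We have
\[
\Ai(-x)=e^{i\pi/3}\Ai(e^{i\pi/3}x)+e^{-i\pi/3}\Ai(e^{-i\pi/3}x).
\]
For $|\arg x|<2\pi/3$ the ratio of the second term to the first is $-e^{2i\vartheta}$ with $\vartheta$ holomorphic. In closed subsectors $\vartheta=\frac23x^{3/2}+\frac\pi4+O(|x|^{-3/2})$. The zeros are given by $\vartheta(\omega_m)=m\pi$. Solving this equation for $x^{3/2}$ yields the function $\xi(m)$ of Section \ref{sec:fried}.

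\begin{prop}\label{airy}
Let $Y$ and $\mathcal E$ be given by \eqref{Y} and \eqref{model}, with $\zeta_1=e^{i\pi/3}\omega_1$. Then $Y(\zeta_1)=0$, $Y'(\zeta_1)=-2i\sqrt\pi$ and $Y''(\zeta_1)\ne0$. Let $\theta<3\pi/2$ be close to $3\pi/2$. On the ray $\arg u=\psi=(\theta-\pi)/3$, the sum $R$ of the convolution powers $\mathcal E^{*j}$, $j\ge1$, is bounded and tends to $R_\infty=-2i\sqrt\pi/Y''(\zeta_1)$.
\end{prop}

\begin{proof}
Put $A_\pm(\zeta)=\Ai(e^{\pm2\pi i/3}\zeta)$. By \cite[9.11.4, 9.2.11, 9.2.9]{DLMF},
\[
Y=\pi^{3/2}(\Ai^2+\mathrm{Bi}^2)=4\pi^{3/2}A_+A_-,\qquad A_+'A_--A_+A_-'=\frac1{2\pi i}.
\]
Therefore
\[
d(\zeta):=1-\frac i{2\sqrt\pi}\,Y'(\zeta)=-4\pi i\,A_+(\zeta)A_-'(\zeta).
\]
The zeros of $d$ are simple. They are $e^{i\pi/3}\omega_m$ and $e^{-i\pi/3}\omega_m'$, where $-\omega_m'<0$ are the zeros of $\Ai'$. This gives the three statements about $\zeta_1$.

Laplace inversion gives, for large $C$,
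\[
R(u)=\frac1{2\pi i}\int_{\Re(e^{i\psi}\zeta)=-C}\Big(\frac1{d(\zeta)}-1\Big)e^{(\zeta_1-\zeta)u}\,d\zeta .
\]
Since $3\psi<\pi/2$, the integral \eqref{Y} may be taken along $\arg u=\psi$. So $Y'=O(|\zeta|^{-3/2})$ in every half plane $\Re(e^{i\psi}\zeta)\le C'$, and we may move the line to the right. At the zeros of $d$, the quantity $\Re(e^{i\psi}\zeta)$ takes the values $\omega_m\cos(\theta/3)$ and $\omega_m'\cos((2\pi-\theta)/3)$. For $\theta$ close to $3\pi/2$ the smallest value occurs at $\zeta_1$ only. Moving the line just past $\zeta_1$, we get $R(u)=-1/d'(\zeta_1)+O(e^{-c|u|})$.
\end{proof}

\begin{thebibliography}{CGJ2}

\bibitem[AM]{AM} K. G. Andersson and R. B. Melrose, The propagation of singularities along gliding rays, Invent. Math. 41 (1977), 197--232.

\bibitem[BB]{BB} R. Balian and C. Bloch, Distribution of eigenfrequencies for the wave equation in a finite domain III, Ann. Physics 69 (1972), 76--160.

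\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, Scattering frequencies and Gevrey 3 singularities, Invent. Math. 90 (1987), 77--114.

\bibitem[CGJ1]{CGJ1} Y. Colin de Verdi\`ere, V. Guillemin and D. Jerison, Singularities of the wave trace near cluster points of the length spectrum, arXiv:1101.0099.

\bibitem[CGJ2]{CGJ2} Y. Colin de Verdi\`ere, V. Guillemin and D. Jerison, Singularities of the wave trace for the Friedlander model, arXiv:1412.7592.

\bibitem[DL]{DLMF} NIST Digital Library of Mathematical Functions.

\bibitem[F]{F} F. G. Friedlander, Diffraction of pulses by a circular cylinder, Comm. Pure Appl. Math. 7 (1954), 705--732.

\bibitem[GM]{GM} V. Guillemin and R. Melrose, The Poisson summation formula for manifolds with boundary, Adv. Math. 32 (1979), 204--232.

\bibitem[K]{K} J. B. Keller, Diffraction by a convex cylinder, IRE Trans. Antennas Propag. 4 (1956), 312--321.

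\bibitem[Kr]{Kr} R. Kress, On the numerical solution of a hypersingular integral equation in scattering theory, J. Comput. Appl. Math. 61 (1995), 345--360.

\bibitem[La]{La} V. F. Lazutkin, The existence of caustics for a billiard problem in a convex domain, Math. USSR-Izv. 7 (1973), 185--214.

\bibitem[Le]{Le} G. Lebeau, R\'egularit\'e Gevrey 3 pour la diffraction, Comm. Partial Differential Equations 9 (1984), 1437--1494.

\bibitem[MM]{MM} S. Marvizi and R. Melrose, Spectral invariants of convex planar regions, J. Differential Geom. 17 (1982), 475--502.

\bibitem[PZ]{PZ} V. B. Philippov and A. B. Zayaev, Rigorous justification of the Friedlander--Keller formulas, J. Soviet Math. 32 (1986), 134--143.

\bibitem[R]{R} F. Rellich, Darstellung der Eigenwerte von $\Delta u+\lambda u=0$ durch ein Randintegral, Math. Z. 46 (1940), 635--636.

\bibitem[S1]{S1} J. Sj\"ostrand, Propagation of analytic singularities for second order Dirichlet problems, Comm. Partial Differential Equations 5 (1980), 41--94.

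\bibitem[S2]{S2} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).

\bibitem[Ze]{Ze} S. Zelditch, Inverse spectral problem for analytic plane domains I: Balian--Bloch trace formula, arXiv:math/0111077.

\bibitem[Zh]{Zh} J. Zhou, Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains, arXiv:2612.42616.

\end{thebibliography}

\end{document}
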